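\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\H{{\mathbb H}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}

\begin{document}
\title{Cheeger constants and cohomological dimension}
\author{Claude}
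\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed arithmetic hyperbolic $n$-manifold of simplest type has finite covers which can be cut, along totally geodesic faces of arbitrarily small area relative to the volume, into convex pieces of cohomological dimension at most $\lfloor n/2\rfloor$. This determines exactly how far Bowen's gap for Cheeger constants extends: the manifolds $\H^n/\Gamma$ with $\cd\Gamma\le k$ have Cheeger constants bounded away from zero if and only if $k<\lfloor n/2\rfloor$. It also yields convex cocompact groups whose limit sets in $S^{n-1}$ have Hausdorff dimension arbitrarily close to $n-1$ and topological dimension only $\lfloor n/2\rfloor-1$, the least possible. More generally, we prove a converse to Bowen's theorem: on a contractible manifold with a compact special lattice, a gap for groups of bounded rational cohomological dimension is always caused by a nonzero $L^2$-Betti number.
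\end{abstract}

\noindent{\bf Keywords}: Cheeger constant, $L^2$-Betti numbers, limit set, special cube complex\\
{\bf MSC}: 57S30, 20F65, 20J05

\tableofcontents

\section{Introduction}

Let $X$ be a contractible complete Riemannian manifold. Call $\Gamma<\Isom(X)$ {\em geometric} if it acts freely and properly discontinuously. The Cheeger constant $h(X/\Gamma)$ is the infimum of $\area(\partial A)/\vol(A)$ over the smooth compact domains $A\subset X/\Gamma$ having at most half of the total volume. For a class of groups $\cF$, Bowen \cite{Bo15} introduced
$$I(X|\cF)=\inf\{h(X/\Gamma):~\Gamma \textrm{ is geometric and isomorphic to a group in }\cF\}$$
and asked when this number is zero. We study the classes $\cC_k$ and $\cC_k^\Q$ of groups with cohomological dimension at most $k$ over $\Z$ and over $\Q$. Thus $\cC_k\subset\cC^\Q_k$, and $\cC_1$ consists of the free groups.

\begin{problem}\label{prob}
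Find the least $k$ for which $I(X|\cC_k)=0$, and the least $k$ for which $I(X|\cC_k^\Q)=0$.
\end{problem}

For the real hyperbolic spaces $\H^2$ and $\H^3$ the answer is $1$. The examples come from pinched surfaces and from fibered $3$-manifolds. When $n$ is even, Bowen used the middle $L^2$-Betti number of $\H^n$ to bound $h(\H^n/\Gamma)$ away from zero for a class which includes all residually finite groups of dimension less than $n/2$. In the other direction, the standard way to make $h$ small is to take a closed manifold with a nonseparating totally geodesic hypersurface and cut a long segment out of its infinite cyclic cover. The groups so obtained have dimension $n-1$. We show that the lower of these two bounds is the correct one.

\begin{defn}
A closed hyperbolic manifold $\H^n/\Lambda$ is {\em filled by hypersurfaces} if there is a locally finite $\Lambda$-invariant family of hyperplanes in $\H^n$ whose complementary components are bounded. Closed arithmetic manifolds of simplest type have this property \cite{BHW11}, so there are examples for every $n\ge2$.
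\end{defn}

\begin{defn}
A {\em convex decomposition} of a closed manifold $\H^n/\Lambda$ is a locally finite $\Lambda$-invariant covering of $\H^n$ by convex $n$-dimensional polyhedra with disjoint interiors. A polyhedron may have infinitely many faces. The {\em pieces} are the quotients $P/\Lambda_P$, one for each orbit of polyhedra, where $\Lambda_P$ is the stabilizer of $P$. Each piece is compact and aspherical, and its fundamental group $\Lambda_P$ is convex cocompact.
\end{defn}

Here is the main theorem.

\begin{thm}\label{thm:main}
Let $n\ge 2$ and let $M$ be a closed hyperbolic $n$-manifold which is filled by hypersurfaces. For every $\epsilon>0$, some finite cover $M'$ of $M$ has a convex decomposition whose pieces $M_1,\ldots,M_t$ satisfy
$$\sum_{i=1}^t\area(\partial M_i)\le\epsilon\vol(M')\qquad\textrm{and}\qquad \cd\pi_1(M_i)\le\lfloor n/2\rfloor\quad\textrm{for all } i.$$
\end{thm}

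We deduce it from a result on special cube complexes (Theorem \ref{thm:tiling}). Together with a form of Bowen's lower bound which applies in all dimensions (Theorem \ref{thm:gap}), it solves Problem \ref{prob} for every real hyperbolic space.

\begin{cor}\label{cor:threshold}
For $n\ge2$ and $k\ge0$,
$$I(\H^n|\cC_k)=0\iff I(\H^n|\cC_k^\Q)=0\iff k\ge\lfloor n/2\rfloor.$$
The same is true if the infima are taken over convex cocompact groups only.
\end{cor}

Kapovich asked how large the Hausdorff dimension of the limit set of a Schottky group can be in higher dimensions (see \cite[Problem 10.27]{Ka08} and \cite{Bo15}). This is the zero-dimensional case of the following question: how much topology must a limit set have when its Hausdorff dimension is nearly maximal? For topological dimension we obtain the exact answer.

\begin{cor}\label{cor:limit}
Let $n\ge2$.
\begin{enumerate}
\item For every $\epsilon>0$ there is a convex cocompact subgroup of $\Isom(\H^n)$ whose limit set has topological dimension $\lfloor n/2\rfloor-1$ and Hausdorff dimension greater than $n-1-\epsilon$.
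\item There is $\epsilon_n>0$ such that, if the limit set of a convex cocompact subgroup of $\Isom(\H^n)$ has Hausdorff dimension greater than $n-1-\epsilon_n$, then its topological dimension is at least $\lfloor n/2\rfloor-1$.
\end{enumerate}
\end{cor}

The method does not need constant curvature. It shows that, once subgroups are taken into account, the obstruction found by Bowen is the only one whenever $X$ has a lattice which is special in the sense of Haglund and Wise.

\begin{thm}\label{thm:converse}
Let $X$ be a contractible complete Riemannian manifold. Let $G<\Isom(X)$ be geometric, cocompact and isomorphic to the fundamental group of a compact special cube complex. For $0\le k<\dim X$ the following are equivalent.
\begin{enumerate}
\item $I(X|\cC^\Q_k)=0$.
\item $b_j^{(2)}(H)=0$ for all $j>k$ and all discrete $H<\Isom(X)$ with a finite classifying space.
\item $b_j^{(2)}(H)=0$ for all $j>k$ and all $H\le G$ with a finite classifying space.
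\end{enumerate}
When they hold, the infimum in (1) is approached by subgroups of $G$ which act cocompactly on convex subcomplexes of the universal cover of the cube complex.
\end{thm}

The closest earlier results are of two kinds. Li and Wise \cite{LW20} found convex subgroups of compact special groups with nearly full growth rate. Their theorem does not concern the dimension of these subgroups. Kielak and Linton \cite{KL24} and Fisher \cite{Fi26} showed that, when the top $L^2$-Betti number vanishes, the kernel of a suitable virtual homomorphism to $\Z$ has rational cohomological dimension one less than the group. This was extended to other residual chains in \cite{FK24,FSP26}. However, a nontrivial normal subgroup of infinite index in a hyperbolic lattice is never convex cocompact, and it need not have the finiteness properties required to repeat the argument. Our contribution is a cutting procedure which has arbitrarily small cost, preserves convexity, and forces the fundamental groups of all pieces down a residual chain. The dimension can then be lowered repeatedly, until an $L^2$-Betti number stops it.

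\begin{remark}\label{rem:chen}
To bound the integral cohomological dimension we use the $\F_p$-Singer theorem for hyperbolic manifolds from a recent preprint of Chen \cite{Chen26}, quoted in Theorem \ref{thm:singer}. Theorem \ref{thm:main} with $\cd_\Q$ in place of $\cd$, the assertion about $\cC_k^\Q$ in Corollary \ref{cor:threshold}, Corollary \ref{cor:limit}(2) and Theorem \ref{thm:converse} are independent of that preprint.
\end{remark}

We do not compute the positive values of $I(\H^n|\cC_k)$.

\begin{question}
Is $I(\H^n|\cC_k)\ge n-1-2k$? Equality holds for $k=0$ and, by Corollary \ref{cor:threshold}, for $n=2k+1$.
\end{question}

\subsection{Outline}

In \S \ref{sec:L2} we recall $L^2$-Betti numbers over an arbitrary field. In \S \ref{sec:drop} we show that if the top one vanishes, then the homological dimension drops along every residual chain with torsion-free abelian quotients. In \S \ref{sec:special} we construct such a chain $H\ge H^\flat\ge H^{\flat\flat}\ge\cdots$ for each subgroup $H$ of a special group. Here $H^\flat$ consists of the loops whose intersection number with every hyperplane is zero.

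The construction itself is in \S \ref{sec:tilings}. Given a convex piece with fundamental group $H$, unwrap it $N$ times across each of its hyperplanes and then cut along every $N$-th lift of each. The cost is $1/N$ and the new pieces are convex. A loop in a new piece has intersection numbers which are divisible by $N$ and smaller than $N$, so it lies in $H^\flat$. After finitely many rounds, the number of which does not depend on $N$, the dimension has dropped. Cutting creates no $L^2$-homology above the middle degree, so we can continue down to that degree. The lower bound is proved in \S \ref{sec:gap}, and the results stated above are deduced in \S \ref{sec:main} and \S \ref{sec:app}.

\section{$L^2$-Betti numbers and cohomological dimension}\label{sec:L2}

Let $\F$ be a field and let $G$ be a subgroup of a right-angled Artin group. Then $G$ is residually torsion-free nilpotent \cite{DK92} and hence bi-orderable. So $\F G$ embeds in a division ring of Malcev--Neumann series. For $H\le G$ let $\cD_H$ be the division subring generated by $\F H$. It is the Hughes-free division ring of $\F H$ and does not depend on the choices made.

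We use the following facts from \cite[\S 3]{OS25}. If $K\vartriangleleft H$, then $\cD_K$ and $H$ generate a crossed product $\cD_K*(H/K)\subset\cD_H$. When $H/K$ is finite this is all of $\cD_H$. When $H/K$ is torsion-free abelian it is an Ore domain with ring of fractions $\cD_H$.

Coefficients in homology are right modules. Define
$$b_j^{(2)}(H;\F)=\dim_{\cD_H}H_j(H;\cD_H)=\dim_{\cD_G}H_j(H;\cD_G).$$
For $\F=\Q$ these are the usual $L^2$-Betti numbers $b_j^{(2)}(H)$ (see \cite{Lu02,Ja21}).

\begin{lem}\label{lem:betti}
Let $H\le G$ and suppose $b^{(2)}_j(H;\F)=0$.
\begin{enumerate}
\item If $K\vartriangleleft H$ has finite index, then $b_j^{(2)}(K;\F)=0$.
\item If $H$ acts on a tree without inversions and $b_j^{(2)}(\,\cdot\,;\F)$ vanishes for every edge stabilizer, then it vanishes for every vertex stabilizer.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $\cD_H=\cD_K\otimes_{\F K}\F H$, so Shapiro's lemma applies. Part (2) follows from the exact sequence
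$$\bigoplus_e H_j(H_e;\cD_G)\to\bigoplus_u H_j(H_u;\cD_G)\to H_j(H;\cD_G),$$
where $e$ and $u$ run over representatives of the orbits of edges and vertices \cite[VII.9]{Br82}.
\end{proof}

\begin{thm}\label{thm:singer}
Let $H$ be the fundamental group of a closed hyperbolic manifold of dimension $l\ge0$, and suppose $H$ embeds in a right-angled Artin group. Then $b_j^{(2)}(H;\F)=0$ for every field $\F$ and every $j>l/2$.
\end{thm}

\begin{proof}
The cases $l=0,1$ are immediate. For $\F=\Q$ this is due to Dodziuk \cite{Do79}. For general $\F$ it is contained in \cite[Theorem 1.1]{Chen26}, which gives vanishing for $j\ne l/2$ whenever $H$ is virtually residually finite rationally solvable. Subgroups of right-angled Artin groups have that property \cite{Ag08}. The case $\F=\F_2$ was also proved by Choi \cite{Choi26}.
\end{proof}

We write $\cd_\F$ and $\hd_\F$ for cohomological and homological dimension over $\F$, and $\cd$ for $\cd_\Z$. None of them increases on passing to a subgroup.

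\begin{lem}\label{lem:cd}
Let $H$ be a group with a finite classifying space.
\begin{enumerate}
\item $\cd_\F H=\hd_\F H$ for every field $\F$.
\item If $\cd_\Q H\le k$, then $\cd_{\F_p}H\le k$ for all but finitely many primes $p$.
\item If $\cd_\F H\le k$ for every prime field $\F$, then $\cd H\le k$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because finitely presented flat modules are projective.

For (2), let $\partial:C_{k+1}\to C_k$ be the boundary map in a finite free resolution over $\Z H$. We have $\cd_\F H\le k$ exactly when the cokernel of $\partial$ over $\F H$ is projective. This happens exactly when $\partial s\partial=\partial$ for some matrix $s$ over $\F H$. A solution over $\Q H$ has only finitely many denominators.

For (3), let $d=\cd H$. The module $V=H^d(H;\Z H)$ is nonzero and finitely generated, and $H^d(H;\F H)=V\otimes_\Z\F$ \cite[VIII.6]{Br82}. Now $V$ has a simple quotient, which is a vector space over some prime field $\F$. Hence $V\otimes_\Z\F\ne0$ and $d\le k$.
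\end{proof}

\section{Dimension drop along a residual chain}\label{sec:drop}

The aim of this section is the following statement.

\begin{prop}\label{prop:drop}
Let $H$ be a subgroup of a right-angled Artin group, and suppose $H$ has a finite classifying space. Let $H=K_0\ge K_1\ge\cdots$ be normal subgroups of $H$ with trivial intersection, such that each $Q_j=K_j/K_{j+1}$ is torsion-free abelian. If $d\ge1$, $\cd_\F H\le d$ and $b_d^{(2)}(H;\F)=0$, then $\hd_\F K_i<d$ for all large $i$.
\end{prop}

This is a variant of the results of \cite{Fi26,FK24,FSP26}. Lemma \ref{lem:union} below is the description of $\cD_H$ given by Okun and Schreve \cite{OS25}, which refines an idea of Kielak \cite{Ki20}. We give the proofs because our chain is prescribed and its quotients need not be finitely generated.

Write $\cD_j=\cD_{K_j}$. Choose coset representatives $t_q\in K_j$ for $q\in Q_j$, with $t_1=1$. Given an invariant total order on $Q_j$, the series $\sum_q a_qt_q$ with $a_q\in\cD_{j+1}$ and well-ordered support form a division ring. This ring contains $\cD_{j+1}*Q_j$ and therefore contains $\cD_j$. So each nonzero $x\in\cD_j$ has an expansion, and a leading coefficient, for each order. Only finitely many leading coefficients of $x$ occur as the order varies. Indeed, $x=ab^{-1}$ for finite sums $a,b\in\cD_{j+1}*Q_j$, and the leading term of $x$ is determined by those of $a$ and $b$.

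Set $R_{i,i}=\F K_i$. For $j<i$, let $R_{j,i}$ be the set of $x\in\cD_j$ whose expansion for every order on $Q_j$ has all of its coefficients in $R_{j+1,i}$. Downward induction on $j$ shows that
\begin{itemize}
\item $R_{j,i}$ is a subring of $\cD_j$ containing $\F K_j$, and containing $R_{j+1,i}$ if $j<i$;
\item $R_{j,i}$ is invariant under conjugation by $H$, which permutes the orders on $Q_j$;
\item $R_{j,i}\subset R_{j,i+1}$.
\end{itemize}
Let $R_j=\bigcup_{i\ge j}R_{j,i}$. Note that $R_{j+1}\subset R_j$.

\begin{lem}\label{lem:union}
$R_0=\cD_H$.
\end{lem}

\begin{proof}
It is enough to show that $R_0$ is a division ring.

\medskip
\noindent{\bf Claim 1}. If $0\ne x\in R_j$ and every leading coefficient of $x$ is invertible in $R_{j+1}$, then $x$ is invertible in $R_j$.

Choose $i>j$ such that $x\in R_{j,i}$ and the finitely many inverses of leading coefficients lie in $R_{j+1,i}$. For any order we can write $x=at_q(1-y)$, where $a$ is the leading coefficient and $y$ is a series with positive support and coefficients in $R_{j+1,i}$. Then $x^{-1}=(1+y+y^2+\cdots)t_q^{-1}a^{-1}$ also has coefficients in $R_{j+1,i}$.

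\medskip
\noindent{\bf Claim 2}. Every nonzero $x\in\F K_j$ is invertible in $R_j$.

We induct on the size of the support of $x$, for all $j$ at once. The case of a single term is clear. Otherwise, multiply by a group element so that the support contains $1$, and let $l\ge j$ be maximal with $x\in\F K_l$. The support meets at least two cosets of $K_{l+1}$. So the leading coefficients of $x\in\cD_l$ are elements of $\F K_{l+1}$ with smaller support. By induction and Claim 1, $x^{-1}\in R_l\subset R_j$.

\medskip
Now fix $i$. Every nonzero element of $R_{j,i}$ is invertible in $R_j$: for $j=i$ this is Claim 2, and Claim 1 passes from $j+1$ to $j$. The case $j=0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drop}]
Take a resolution of $\F$ of length $d$ by finitely generated projective $\F H$-modules. After adding complementary summands to its last two terms, we obtain a matrix $A$ over $\F H$, say with $r$ rows, such that
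$$H_d(H;V)=\{x\in V^r:~xA=0\}$$
for every right $\F H$-module $V$. Since $H_d(H;\cD_H)=0$, there is a matrix $B$ over $\cD_H$ with $AB=1$. By Lemma \ref{lem:union}, the entries of $B$ lie in $R_{0,i}$ for all large $i$. For such $i$, we have $H_d(H;V)=0$ whenever $V$ is an $\F H$-submodule of an $R_{0,i}$-module.

Let $U$ be a right $\F K_i$-module, and set $U_j=U\otimes_{\F K_i}\F K_j$ for $j\le i$. We claim that $U_j$ is an $\F K_j$-submodule of an $R_{j,i}$-module $\widehat U_j$. Take $\widehat U_i=U$. Given $\widehat U_{j+1}$, fix one order on $Q_j$. Let $\widehat U_j$ consist of the series $\sum_q u_qt_q$ with $u_q\in\widehat U_{j+1}$ and well-ordered support. The rule
$$(ut_q)(at_{q'})=u\,(t_qat_q^{-1})(t_qt_{q'}t_{qq'}^{-1})\,t_{qq'}$$
makes $\widehat U_j$ a module over the ring of series with coefficients in $R_{j+1,i}$, and hence over $R_{j,i}$. It contains $U_j=\bigoplus_qU_{j+1}t_q$, as claimed.

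By Shapiro's lemma, $H_d(K_i;U)=H_d(H;U_0)=0$. Since $U$ is arbitrary, $\hd_\F K_i<d$.
\end{proof}

\section{Special cube complexes}\label{sec:special}

In this section and the next, $Y$ is a compact connected nonpositively curved cube complex with universal cover $\widetilde Y$ and fundamental group $G$. We assume that $Y$ is special \cite{HW08}: its hyperplanes are embedded and two-sided, none directly self-osculates, and no two inter-osculate. In $\widetilde Y$ these conditions read as follows, where $e,e'$ are any two distinct edges at a vertex $y$, and $W,W'$ are their dual hyperplanes.
\begin{itemize}
\item[(S1)] The hyperplanes have $G$-invariant co-orientations, and no hyperplane crosses a translate of itself.
\item[(S2)] No element of $G$ takes the side of $W$ containing $y$ to the side of $W'$ containing $y$.
\item[(S3)] If a translate of $W$ crosses $W'$, then $e$ and $e'$ span a square.
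\end{itemize}

A subgroup of $G$ is {\em convex} if it acts cocompactly on a nonempty convex subcomplex of $\widetilde Y$. Convex subgroups have finite classifying spaces. Hyperplane stabilizers are convex, and so are finite-index subgroups and finite intersections of convex subgroups. (For an intersection, thicken the convex subcomplexes until they meet and then intersect them.) By \cite{HW08}, $G$ embeds in a right-angled Artin group, and every convex subgroup is separable, that is, an intersection of finite-index subgroups of $G$.

For vertices $x,y$ and a set $O$ of hyperplanes, let $\langle x,y\rangle_O$ be the number of hyperplanes in $O$ separating $x$ from $y$, counted with sign $+1$ when $y$ is on the positive side and $-1$ otherwise. Then $\langle x,z\rangle_O=\langle x,y\rangle_O+\langle y,z\rangle_O$. If $O$ is invariant under $H\le G$, then $\chi_O(h)=\langle x,hx\rangle_O$ is independent of $x$ and defines a homomorphism $H\to\Z$.

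\begin{defn}
For $H\le G$, let $H^\flat$ be the intersection of the kernels of the homomorphisms $\chi_O:H\to\Z$, as $O$ runs over the $H$-orbits of hyperplanes. Set $H^{(0)}=H$ and $H^{(j+1)}=(H^{(j)})^\flat$.
\end{defn}

The operation $\flat$ commutes with conjugation. So each $H^{(j)}$ is normal in $H$, and $H^{(j)}/H^{(j+1)}$ is torsion-free abelian. Also,
\begin{equation}\label{eqn:monotone}
H_1\le H_2\quad\Longrightarrow\quad H_1^\flat\le H_2^\flat,
\end{equation}
because every $H_2$-orbit is a union of $H_1$-orbits. The next lemma is an analogue of Agol's theorem that right-angled Coxeter groups are virtually residually finite rationally solvable \cite{Ag08}.

\begin{lem}\label{lem:residual}
For every $H\le G$ we have $\bigcap_jH^{(j)}=\{1\}$.
\end{lem}

\begin{proof}
By (\ref{eqn:monotone}) we may take $H=G$. Suppose $g\ne1$ lies in every $G^{(j)}$. Let $e_1\cdots e_L$ be a geodesic edge path from a vertex $v$ to $gv$. Its dual hyperplanes $W_1,\ldots,W_L$ are distinct. Choose $j$ so that the orbits of $G^{(j)}$ and of $G^{(j+1)}$ induce the same partition of $\{W_1,\ldots,W_L\}$. Since $g\in(G^{(j)})^\flat$, no class of this partition is a singleton.

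Choose $a<b$ with $W_a$ and $W_b$ in the same class and $b-a$ minimal. Then $W_{a+1},\ldots,W_b$ lie in distinct $G^{(j)}$-orbits, and $W_b=hW_a$ for some $h\in G^{(j+1)}$. Let $x$ be the terminal vertex of $e_a$ and $y$ the initial vertex of $e_b$. For every $G^{(j)}$-orbit $O$,
\begin{equation}\label{eqn:zero}
\langle x,y\rangle_O+\langle y,hx\rangle_O=\chi_O(h)=0.
\end{equation}
Both $y$ and $hx$ lie in the carrier of $W_b$. So every hyperplane separating them either equals or crosses $W_b$.

First let $O$ be the orbit of $W_b$. The first term of (\ref{eqn:zero}) is zero, and by (S1) only $W_b$ can contribute to the second. Hence $y$ and $hx$ lie on the same side of $W_b$. Since $x$ and $y$ lie on the same side of $W_a$, the element $h$ takes the side of $W_a$ containing $y$ to the side of $W_b$ containing $y$.

Next let $O$ be the orbit of $W_c$, where $a<c<b$. The first term of (\ref{eqn:zero}) is $\pm1$, so some translate of $W_c$ crosses $W_b=hW_a$. By (S3), an edge dual to $W_a$ at the initial vertex of $e_c$ spans a square with $e_c$. The opposite side of this square is an edge dual to $W_a$ at the terminal vertex of $e_c$. Starting with $e_a$ and taking $c=a+1,\ldots,b-1$ in turn, we obtain an edge at $y$ dual to $W_a$. This edge, the edge $e_b$ and the element $h$ contradict (S2).
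\end{proof}

\section{Tilings by convex subcomplexes}\label{sec:tilings}

For a finite set $\sigma$ of hyperplanes of $\widetilde Y$, let $G_\sigma$ be the subgroup preserving each member of $\sigma$. In particular, $G_\emptyset=G$.

\begin{defn}
Let $k\ge0$. A subgroup $H\le G$ is {\em $k$-small over $\F$} if $b_j^{(2)}(H\cap G_\sigma;\F)=0$ for all $j>k$ and all finite sets $\sigma$.
\end{defn}

This property passes to conjugates and, by Lemma \ref{lem:betti}(1), to normal subgroups of finite index.

\begin{defn}
A {\em tiling} $(G',\cT)$ consists of a finite-index normal subgroup $G'\vartriangleleft G$ and a $G'$-invariant family $\cT$ of convex subcomplexes of $\widetilde Y$, called {\em tiles}, whose vertex sets partition the vertices of $\widetilde Y$. The {\em tile groups} are the stabilizers $G'_C$ of the tiles $C\in\cT$ in $G'$. An edge is {\em lost} if its endpoints lie in different tiles. The {\em loss} of the tiling is the proportion of the edges of $\widetilde Y/G'$ which are lost.
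\end{defn}

There are finitely many orbits of tiles. Two vertices of a tile $C$ which lie in the same $G'$-orbit lie in the same $G'_C$-orbit. So $G'_C$ acts cocompactly on $C$ and is convex. We will prove:

\begin{thm}\label{thm:tiling}
Let $k\ge0$ and $\epsilon>0$. If $G$ is $k$-small over $\Q$, then there is a tiling with loss less than $\epsilon$ all of whose tile groups have $\cd_\Q\le k$. If $G$ is $k$-small over every prime field, then the tiling can be chosen so that all tile groups have $\cd\le k$.
\end{thm}

The basic step is the following. The Mayer--Vietoris argument for part (3) is in the spirit of \cite{OS16}.

\begin{lem}[Cutting Lemma]\label{lem:cut}
Let $H\le G$ act cocompactly on a convex subcomplex $C$, and let $N\ge1$. There are a finite-index normal subgroup $H'\vartriangleleft H$ and an $H'$-invariant partition of the vertices of $C$ into vertex sets of convex subcomplexes such that:
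\begin{enumerate}
\item a proportion at most $1/N$ of the edges of $C/H'$ come from edges joining different parts;
\item the stabilizer in $H'$ of each part is contained in $H^\flat$;
\item for all $k$ and $\F$, if $H$ is $k$-small over $\F$ then so is each of these stabilizers.
\end{enumerate}
\end{lem}

\begin{proof}
Let $O_1,\ldots,O_r$ be the $H$-orbits of hyperplanes dual to edges of $C$. For any other orbit $O$ we have $\chi_O=0$ on $H$. Fix a vertex $v\in C$, write $\chi_a=\chi_{O_a}$ and $f_a(x)=\langle v,x\rangle_{O_a}$, and set
$$H'=\{h\in H:~\chi_a(h)\equiv0 \bmod N\textrm{ for }1\le a\le r\}.$$
Note that $f_a(hx)=f_a(x)+\chi_a(h)$ for $h\in H$.

By (S1), the hyperplanes in $O_a$ are pairwise disjoint. Hence for $W\in O_a$ there is an integer $\ell(W)$ such that $f_a$ takes the values $\ell(W)$ and $\ell(W)+1$ at the ends of every edge dual to $W$. The residue of $\ell(W)$ modulo $N$ is $H'$-invariant. Choose a residue $t_a$ which accounts for at most $1/N$ of the edges of $C/H'$ dual to $O_a$, and let
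$$O'_a=\{W\in O_a:~\ell(W)\equiv t_a\bmod N\}.$$
Put two vertices of $C$ in the same part if no hyperplane of $O'_1\cup\cdots\cup O'_r$ separates them. Each part is cut out of $C$ by half-spaces, so it spans a convex subcomplex. Statement (1) holds by the choice of the $t_a$.

Let $C'$ be a part and $B$ its stabilizer in $H'$. Along an edge of $C'$, the function $f_a$ changes by at most $1$, and it never passes between $t$ and $t+1$ with $t\equiv t_a$. Since $C'$ is connected, the values of $f_a$ on $C'$ lie among $N$ consecutive integers. So $|\chi_a(h)|<N$ for $h\in B$. As $N$ divides $\chi_a(h)$, we get $\chi_a(h)=0$. This proves (2).

Let $T_a$ be the tree dual to the disjoint family $O'_a$, and let $u_a$ be its vertex corresponding to the region which contains $C'$. The group $H'$ acts on $T_a$ without inversions. Put $B_0=H'$, and let $B_a$ be the stabilizer of $u_a$ in $B_{a-1}$. Then $B_r=B$. If $H$ is $k$-small then so is $B_0$. Suppose $B_{a-1}$ is $k$-small, and let $\sigma$ be a finite set of hyperplanes. The group $B_{a-1}\cap G_\sigma$ acts on $T_a$ with edge stabilizers $B_{a-1}\cap G_{\sigma\cup\{W\}}$ for $W\in O'_a$, and the stabilizer of $u_a$ is $B_a\cap G_\sigma$. By Lemma \ref{lem:betti}(2), $B_a$ is $k$-small. This proves (3).
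\end{proof}

We can cut all tiles at once.

\begin{lem}\label{lem:refine}
Let $(G',\cT)$ be a tiling and $N\ge1$. There is a tiling $(G'',\cT')$, with loss at most $1/N$ more than that of $(G',\cT)$, such that each $C'\in\cT'$ lies in a tile $C\in\cT$ and
$$G''_{C'}\le(G'_C)^\flat.$$
For all $k$ and $\F$, if $G'_C$ is $k$-small over $\F$ then so is $G''_{C'}$.
\end{lem}

\begin{proof}
Choose one tile $C$ from each $G'$-orbit and apply Lemma \ref{lem:cut} to $H=G'_C$. Each of the resulting subgroups $H'$ is convex, hence separable in $G$, and has finite index in $H$. So there is a finite-index normal subgroup $G''\vartriangleleft G$ with $G''\le G'$ and $G''\cap H\le H'$ for each of these finitely many pairs.

Every $G''$-orbit of tiles has a representative $gC$ with $g\in G'$ and $C$ one of the chosen tiles. The $g$-translate of the partition of $C$ is invariant under $G''_{gC}=g(G''\cap H)g^{-1}$. Extend these partitions $G''$-equivariantly to obtain $\cT'$. The complex $gC/G''_{gC}$ is a finite cover of $C/H'$, so at most $1/N$ of its edges are lost. Finally, each new tile group is conjugate by an element of $G'$ to $G''\cap B$, where $B$ is one of the stabilizers in Lemma \ref{lem:cut}. The remaining assertions now follow from parts (2) and (3) of that lemma.
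\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tiling}]
Start from the tiling $(G,\{\widetilde Y\})$, which has loss zero. All further tilings will be obtained by repeated use of Lemma \ref{lem:refine}. So their tile groups are $k$-small over every field over which $G$ is. Moreover, each new tile group is contained in an old one, so bounds on dimension persist once they have been achieved.

\medskip
\noindent{\bf Claim}. Suppose that the tile groups of a tiling are $k$-small over $\F$ and have $\cd_\F\le d$, where $d>k$. Then for every $\eta>0$, repeated use of Lemma \ref{lem:refine} gives a tiling whose tile groups have $\cd_\F\le d-1$, while increasing the loss by at most $\eta$.

\medskip
Each tile group $H$ has a finite classifying space and $b_d^{(2)}(H;\F)=0$. By Lemma \ref{lem:residual} and Proposition \ref{prop:drop}, $\hd_\F H^{(i)}<d$ for all large $i$. There are finitely many conjugacy classes of tile groups, so one $i$ works for all of them. Apply Lemma \ref{lem:refine} $i$ times with $N\ge i/\eta$. By (\ref{eqn:monotone}), each resulting tile group lies in $H^{(i)}$ for one of the original tile groups $H$. It has a finite classifying space, so Lemma \ref{lem:cd}(1) proves the claim.

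Using the claim at most $\dim Y$ times with $\F=\Q$, we obtain a tiling with loss less than $\epsilon/2$ whose tile groups have $\cd_\Q\le k$. This proves the first statement. By Lemma \ref{lem:cd}(2), these groups have $\cd_{\F_p}\le k$ for all $p$ outside a finite set of primes. If $G$ is $k$-small over every prime field, use the claim at most $\dim Y$ times for each prime in this set, adding less than $\epsilon/2$ to the loss in total. Lemma \ref{lem:cd}(3) finishes the proof.
\end{proof}

\section{A variant of Bowen's Theorem}\label{sec:gap}

To see that these constructions are optimal, we need a form of Bowen's theorem \cite{Bo15} in which the nonzero $L^2$-Betti number may belong to any discrete subgroup of finite type. We prove it by a dimension count of the kind used by Gaboriau \cite{Ga02}.

\begin{thm}\label{thm:gap}
Let $X$ be a contractible complete Riemannian manifold admitting a cocompact geometric group of isometries. Let $H<\Isom(X)$ be discrete, with a finite classifying space and with $b_d^{(2)}(H)>0$ for some $d\ge1$. Then $I(X|\cC^\Q_{d-1})>0$.
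\end{thm}

\begin{proof}
The group $\cI=\Isom(X)$ acts properly and cocompactly on $X$. It contains a lattice, so it is unimodular. Let $\Gamma<\cI$ be geometric with $\cd_\Q\Gamma<d$. Let $\Omega=\Gamma\backslash\cI$, with the right-invariant measure $\mu$ induced by a fixed Haar measure.

Let $\widetilde K$ be the universal cover of a finite classifying space for $H$. Let $\Sigma_j$ be its set of $j$-cells, oriented invariantly, and let $T_j\subset\Sigma_j$ be a set of orbit representatives. Choose a finite set $S\subset H$ such that $\partial\tau$ is supported on $ST_{d-1}$ for all $\tau\in T_d$. Let $\cE_j$ be the space of those $z\in L^2(\Omega;\ell^2\Sigma_j)$ for which there is a compact set $Q\subset\Omega$ such that
$$z(\omega)(x\tau)=0\quad\textrm{whenever } x\in H,~\tau\in T_j\textrm{ and }\omega x\notin Q.$$
These spaces form a chain complex, with $\partial$ acting pointwise in $\omega$.

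\medskip
\noindent{\bf Claim 1}. $H_d(\cE_*)=0$.

\begin{proof}[Proof of Claim 1]
Let $E$ be the space of $L^2$ functions on $\cI\times H$ which vanish outside $Q\times H$ for some compact $Q\subset\cI$. Let $\Gamma$ act by left translation on the first factor and $H$ by right translation on both factors. Each of the two actions on $\cI$ has a Borel fundamental domain such that every compact set meets only finitely many of its translates. Decomposing functions over these translates shows that $E$ is free both as a $\C\Gamma$-module and as a $\C H$-module. Writing $E_\Gamma$ and $E_H$ for the coinvariants, we get
$$H_d(H;E_\Gamma)=H_d(\Gamma\times H;E)=H_d(\Gamma;E_H)=0.$$
Summing over $\Gamma$ identifies $E_\Gamma$ with the $L^2$ functions on $\Omega\times H$ which vanish outside $Q\times H$ for some compact $Q\subset\Omega$. The map sending $\varphi\otimes c$ to $z(\omega)=\sum_{x\in H}\varphi(\omega x,x)\,xc$ is an isomorphism of chain complexes from $E_\Gamma\otimes_{\Z H}C_*(\widetilde K)$ to $\cE_*$.
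\end{proof}

\noindent{\bf Claim 2}. Every relatively compact Borel set $F\subset\Omega$ satisfies
$$b_d^{(2)}(H)\,\mu(F)\le|T_{d-1}|\sum_{s\in S}\mu(Fs\setminus F).$$

\begin{proof}[Proof of Claim 2]
Consider measurable fields of closed subspaces $V(\omega)\subset\ell^2\Sigma_j$ which are equivariant, meaning that $V(\omega x)=x^{-1}V(\omega)$ for $x\in H$. With $P$ denoting orthogonal projection, set
$$\dim V=\int_\Omega\sum_{\tau\in T_j}\|P_{V(\omega)}\tau\|^2\,d\mu(\omega).$$
This is additive on orthogonal sums. If $U(\omega):\ell^2\Sigma_d\to\ell^2\Sigma_{d-1}$ is an equivariant field of operators, then invariance of $\mu$ gives
$$\int\sum_{\tau\in T_d}\|U(\omega)\tau\|^2d\mu=\int\sum_{\tau\in T_d}\sum_{\tau'\in T_{d-1}}\sum_{x\in H}|\langle U(\omega x)x^{-1}\tau,\tau'\rangle|^2d\mu=\int\sum_{\tau'\in T_{d-1}}\|U(\omega)^*\tau'\|^2d\mu.$$
So the initial and final spaces of an equivariant field of partial isometries have equal dimension.

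Now let
$$L(\omega)=\{x\tau:~\tau\in T_d,~\omega x\in F\},\qquad L'(\omega)=\{x\tau':~\tau'\in T_{d-1},~\omega x\in FS\}.$$
Then $\partial$ maps $\ell^2L(\omega)$ into $\ell^2L'(\omega)$. Let $Z(\omega)$ be the kernel of this map and $V(\omega)$ the closure of its image. By polar decomposition,
$$\dim Z+\dim V=\dim\ell^2L=|T_d|\,\mu(F).$$

Let $B_j$ be the closure of $\partial(\ell^2\Sigma_{j+1})$, and let $r_j=\sum_{\tau\in T_j}\|P_{B_j}\tau\|^2$ be its von Neumann dimension. Then $|T_d|=r_d+b_d^{(2)}(H)+r_{d-1}$. For each $d$-cell $\rho$, the function $\omega\mapsto P_{Z(\omega)}\rho$ is bounded and vanishes outside a set of finite measure, and its value at $\omega$ is supported in $L(\omega)$. So it is a cycle in $\cE_d$, and by Claim 1 it is a boundary. Therefore $Z(\omega)\subset B_d\cap\ell^2L(\omega)$ almost everywhere, which gives $\dim Z\le r_d\,\mu(F)$. Likewise $V(\omega)\subset B_{d-1}\cap\ell^2L'(\omega)$ gives $\dim V\le r_{d-1}\,\mu(FS)$. Thus
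$$\big(b_d^{(2)}(H)+r_{d-1}\big)\,\mu(F)\le r_{d-1}\,\mu(FS).$$
The claim follows because $r_{d-1}\le|T_{d-1}|$.
\end{proof}

It remains to pass from $\Omega$ to $X/\Gamma$. All constants below are independent of $\Gamma$. Choose a compact set $D\subset X$ whose interior meets every $\cI$-orbit. Choose a smooth compact connected domain $D'$ containing $D\cup SD$. For a function $u\ge0$ on $X/\Gamma$, viewed also as a function on $X$,
\begin{equation}\label{eqn:unfold}
\int_\Omega\int_Du(gx)\,dx\,d\mu(\Gamma g)=\int_{X/\Gamma}u\,w_D,
\end{equation}
where $w_D(y)$ is the Haar measure of $\{g\in\cI:~y\in gD\}$. The function $w_D$ is $\cI$-invariant and lies between two positive constants. The same holds for $D'$.

Let $f\ge0$ be smooth and compactly supported on $X/\Gamma$, and put $\tilde f(\Gamma g)=\int_Df(gx)\,dx$. This is a compactly supported continuous function on $\Omega$. Since $\vol(sD)=\vol(D)$, the Poincar\'e inequality on $D'$ gives
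$$|\tilde f(\Gamma gs)-\tilde f(\Gamma g)|\le c_1\int_{D'}|\nabla f|(gx)\,dx\qquad(s\in S).$$
Applying Claim 2 to the sets $\{\tilde f>t\}$ and integrating over $t>0$ gives
$$b_d^{(2)}(H)\int\tilde f\,d\mu\le|T_{d-1}|\sum_{s\in S}\int|\tilde f(\omega s)-\tilde f(\omega)|\,d\mu(\omega).$$
With (\ref{eqn:unfold}), these two inequalities imply $\int f\le c_2\int|\nabla f|$ on $X/\Gamma$. Letting $f$ approximate the indicator function of a smooth compact domain, we obtain $h(X/\Gamma)\ge1/c_2$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:converse}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $M=\H^n/\Lambda$ and $m=\lfloor n/2\rfloor$. Let $\cW$ be a locally finite $\Lambda$-invariant family of hyperplanes of $\H^n$ with bounded complementary components. We call its members {\em walls} and the components {\em chambers}. There are finitely many orbits of chambers.

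By Sageev's construction \cite{Sa97} (see also \cite{BHW11}), $\Lambda$ acts freely and cocompactly on a CAT(0) cube complex $\widetilde Y$ whose hyperplanes correspond bijectively to the walls. Each chamber determines a vertex of $\widetilde Y$, lying on the corresponding side of every hyperplane. Chambers with a common facet determine adjacent vertices. By Agol's theorem on cubulated hyperbolic groups \cite{Ag13}, there is a finite-index subgroup $G\le\Lambda$ for which $Y=\widetilde Y/G$ is special.

We claim that $G$ is $m$-small over every field. Let $\sigma$ be a finite set of walls and let $L\subset\H^n$ be their intersection. Every nontrivial element of $G_\sigma$ is loxodromic, and its axis lies in each wall that it preserves. So $G_\sigma$ is trivial if $L$ is empty. Otherwise $L$ is a totally geodesic subspace. Only finitely many walls meet a given compact set, so only finitely many cosets $gG_\sigma$ have $gL$ meeting a given compact fundamental set for $G$. Hence $G_\sigma$ acts cocompactly on $L$. It is therefore the fundamental group of a closed hyperbolic manifold of dimension at most $n$, and the claim follows from Theorem \ref{thm:singer}.

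Let $\eta>0$. Theorem \ref{thm:tiling} provides a tiling $(G',\cT)$ with loss less than $\eta$ whose tile groups have $\cd\le m$. The vertex set of a convex subcomplex is an intersection of half-spaces of $\widetilde Y$. So the chambers whose vertices belong to a tile $C$ are exactly the chambers in a certain intersection of half-spaces of $\H^n$. If there are any, the closure $P_C$ of their union is a convex polyhedron, and its stabilizer in $G'$ is $G'_C$. These polyhedra form a convex decomposition of $M'=\H^n/G'$.

Each facet of a chamber which lies on the boundary of some $P_C$ determines a lost edge, and distinct facets determine distinct edges. Let $A$ be the largest area of a facet and $e$ the number of edges of $Y$. Then
$$\sum_i\area(\partial M_i)\le2A\,\eta\,e\,[G:G']=\frac{2Ae}{\vol(\H^n/G)}\,\eta\,\vol(M').$$
This proves the theorem when $\eta$ is small. If Theorem \ref{thm:singer} is used only for $\F=\Q$, the same argument gives pieces with $\cd_\Q\le m$, as stated in Remark \ref{rem:chen}.
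\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Theorem \ref{thm:gap} shows that (1) implies (2), and (2) obviously implies (3).

Assume (3), and write $G=\pi_1(Y)$ with $Y$ compact and special. The groups $G_\sigma$ are convex, so they have finite classifying spaces. Hence $G$ is $k$-small over $\Q$. Let $\eta>0$, and let $(G',\cT)$ be a tiling with loss less than $\eta$ whose tile groups have $\cd_\Q\le k$. Since $k<\dim X=\cd_\Q G$, the tile groups have infinite index in $G$. So the manifolds $X/G'_C$ have infinite volume.

Fix a vertex $v\in\widetilde Y$ and a smooth compactly supported function $\theta\ge0$ on $X$ with $\sum_{g\in G}\theta\circ g^{-1}=1$. Let $D$ be the support of $\theta$, and let $S=\{s\in G:~sD\cap D\ne\emptyset\}$. For each tile $C$, the function
$$f_C=\sum_{g\in G,\ gv\in C}\theta\circ g^{-1}$$
descends to a compactly supported function on $X/G'_C$. Summing over representatives of the orbits of tiles, we have
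$$\sum_C\int_{X/G'_C}f_C=[G:G']\vol(X/G).$$

The function $\sum_{C\in\cT}|\nabla f_C|$ on $X$ is bounded independently of the tiling. It vanishes on $gD$ unless $gv$ and $gsv$ lie in different tiles for some $s\in S$. In that case the $g$-translate of a fixed edge path from $v$ to $sv$ contains a lost edge. So the number of such cosets $G'g$ is at most a constant times $\eta[G:G']$. Therefore
$$\sum_C\int_{X/G'_C}|\nabla f_C|\le c\,\eta\sum_C\int_{X/G'_C}f_C,$$
with $c$ independent of $\eta$. For some tile with $f_C\ne0$ we have $\int|\nabla f_C|\le c\eta\int f_C$. The coarea formula and Sard's theorem now give $h(X/G'_C)\le c\eta$. This proves (1) and the last assertion.
\end{proof}

\section{Applications}\label{sec:app}

Throughout this section $m=\lfloor n/2\rfloor$.

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Let $H$ be a torsion-free cocompact lattice in $\Isom(\H^{2m})\le\Isom(\H^n)$. Then $b_m^{(2)}(H)>0$ by \cite{Do79} (or \cite[Theorem 5.12]{Lu02}). So for $k<m$, Theorem \ref{thm:gap} gives $I(\H^n|\cC_k)\ge I(\H^n|\cC_k^\Q)>0$.

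Conversely, apply Theorem \ref{thm:main} to a closed arithmetic $n$-manifold of simplest type. The volumes of the pieces add up to $\vol(M')$. So some piece $P/\Gamma$ has boundary area at most $\epsilon$ times its volume. The group $\Gamma$ is convex cocompact with $\cd\Gamma\le m<n$. It has infinite index in $\pi_1(M')$, so $\H^n/\Gamma$ has infinite volume. The piece embeds in $\H^n/\Gamma$, and smoothing its corners shows that $h(\H^n/\Gamma)\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
A convex cocompact group has a torsion-free subgroup of finite index, which has the same limit set. So let $\Gamma$ be infinite, torsion-free and convex cocompact. We may assume that it is not a lattice. Let $\delta$ be the Hausdorff dimension of its limit set, and let $h$ and $\lambda_0$ be the Cheeger constant and the bottom of the Laplace spectrum of $\H^n/\Gamma$. We use three known results.
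\begin{itemize}
\item The limit set has topological dimension $\cd\Gamma-1$ \cite{BM91}.
\item $h^2/4\le\lambda_0\le c_nh$, where $c_n$ depends only on $n$ \cite{Ch70,Bu82}.
\item $\lambda_0=\delta(n-1-\delta)$ if $\delta\ge(n-1)/2$, and $\lambda_0=(n-1)^2/4$ otherwise \cite{Su87}.
\end{itemize}
By the last two, a sequence of such groups has $h\to0$ if and only if $\delta\to n-1$. By Corollary \ref{cor:threshold}, there is no such sequence with $\cd\Gamma<m$. This proves (2). There is such a sequence with $\cd\Gamma\le m$, and then $\cd\Gamma=m$ for all but finitely many of its terms. This proves (1).
\end{proof}

\end{document}
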